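\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{oss}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\B}{\mathbb B}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Tc}{\mathcal T}
\newcommand{\F}{\mathfrak F}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\les}{\lesssim}
\newcommand{\n}{\mathsf n}
\newcommand{\NN}{\mathsf N}
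\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\textbf{The singular set of Fueter maps with analytic data\\ has dimension zero}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Fueter maps, the three-dimensional case of triholomorphic maps, from a real-analytic framed $3$-manifold into an arbitrary compact hyperK\"ahler manifold. For a sequence with bounded energies we prove that, outside a closed set of Hausdorff dimension zero, the weak limit is smooth and the defect measure is locally a constant multiple of length on an analytic arc. This establishes in dimension three, for analytic data, the codimension-three bound conjectured by Bellettini and Tian. The bound is optimal. There is no restriction on the energy or on the bubbles. The proof combines a stratified inequality for almost holomorphic spheres in a holomorphic symplectic manifold with a unique continuation theorem for the width of a tube of bubbles.
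\end{abstract}

\section{Introduction}

Fueter maps generate hyperK\"ahler Floer homology \cite{HNS} and are expected to govern the bubbling of $G_2$-instantons \cite{DS}. Any attempt to count them requires an understanding of their degenerations.

Let $\Mc$ be a real-analytic $3$-manifold, not necessarily closed, with a real-analytic frame $(e_1,e_2,e_3)$ that we declare orthonormal. For $\xi\in S^2$ put $e_\xi=\sum\xi_ae_a$. Let $\Nc^{4n}$ be a compact hyperK\"ahler manifold, with complex structures $I,J,K$ and K\"ahler forms $\om_I=\langle I\cdot,\cdot\rangle$, $\om_J$, $\om_K$; these are automatically analytic. Let $\mathfrak p(x,y)\in T_y\Nc$ be analytic on $\Mc\times\Nc$. We call $u\in W^{1,2}(\Mc,\Nc)$ an \textit{admissible Fueter map} if
\begin{equation}\label{eq:F}
\F u:=I\,du(e_1)+J\,du(e_2)+K\,du(e_3)-\mathfrak p(x,u)=0
\end{equation}
and
\begin{equation}\label{eq:closed}
d(u^*\om_I)=d(u^*\om_J)=d(u^*\om_K)=0 .
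\end{equation}
Smooth solutions are admissible. For $\mathfrak p=0$, equation \eqref{eq:F} says that $u$ is an $\R$-invariant triholomorphic map on the almost hyper-Hermitian manifold $\R\times\Mc$. If moreover $\Mc$ is flat and the frame is parallel, then \eqref{eq:closed} says that $u$ is stationary harmonic.

Consider admissible Fueter maps $u_\ell$ with bounded energies. Along a subsequence,
$$u_\ell\rightharpoonup u\ \text{ in }W^{1,2},\qquad |\nabla u_\ell|^2\,d\Hc^3\rightharpoonup\mu=|\nabla u|^2\,d\Hc^3+\nu .$$
The density $\Theta(x)=\lim_{r\to0}\mu(B_r(x))/4r$ exists everywhere. By the work of Walpuski \cite{Wa} and Bellettini--Tian \cite{BT}, which builds on that of Lin \cite{Lin}, the \textit{blow-up set} $\Sigma=\{\Theta>0\}$ is closed, rectifiable and of locally finite length. The convergence is smooth away from $\Sigma$, and the \textit{defect measure} $\nu$ is accounted for by holomorphic spheres. These results give no bound better than $1$ for the dimension of the set $\mathrm{Sing}_u\subset\Sigma$ where $u$ is not smooth. Bellettini and Tian conjectured that, for triholomorphic maps, $\mathrm{Sing}_u$ has codimension at least three and $\Sigma$ consists of pseudoholomorphic varieties. Walpuski conjectured that in dimension three the singular set is at most countable and the bubbling locus is a graph.

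Call $x\in\Sigma$ \textit{regular} if, near $x$, the map $u$ is smooth and $\nu$ is $2\Theta(x)$ times length on an integral curve of some $e_\xi$ through $x$. In that case $\Sigma$ coincides with this curve near $x$.

\begin{thm}\label{thm:main}
The points of $\Sigma$ that are not regular form a closed set of Hausdorff dimension zero. In particular $\dim_{\Hc}\mathrm{Sing}_u=0$.
\end{thm}

A constant sequence gives the following special case.

\begin{cor}\label{cor:main}
The singular set of an admissible Fueter map has Hausdorff dimension zero.
\end{cor}

Point singularities do occur. Foscolo and Trinca \cite{FT} construct homogeneous stationary Fueter maps from $\R^3$ into K3 surfaces, so the codimension cannot be improved.

\medskip

For a stationary harmonic map on a $3$-manifold, Bethuel's theorem \cite{Be} gives $\Hc^1(\mathrm{Sing})=0$. Dimension reduction improves on this when bubbling is excluded; see \cite{Lin}, and \cite{Es} for Fueter maps. It says nothing at a singular point whose blow-up is a constant map together with a line of bubbles, as in the examples of Hardt--Lin--Poon \cite{HLP}. This is a real obstruction: Jiang, Li and Yu \cite{JLY} have recently shown that every compact null subset of a line is the singular set of a stationary harmonic map into some \textit{smooth} target. Their work leaves the analytic case open. Positive results in the presence of bubbles are known for pseudoholomorphic maps into projective varieties \cite{RT,Ca}; see also the preprint \cite{HL} on maps from closed hyperK\"ahler surfaces into quartic K3 surfaces. Our argument does not use projectivity.

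The following heuristic guides the proof. Near a point of the troublesome kind, the map looks like a smooth solution $v$ with a thin tube of bubbles inserted along an integral curve of $e_\xi$. The bubbles attach without a neck only where $v$ lies on a rational curve; this constraint is also the basis of Rzemieniecki's work on the non-genericity of bubbling \cite{Rz}. If $v$ misses the rational curves by $f(t)$, then the scale $\lambda(t)$ of the bubbles should obey $\lambda'\log(1/|\lambda|)\approx f$. Zeros of $\lambda$ can then accumulate only where $f$ vanishes to infinite order. Now $f$ is analytic except for the influence of the tube itself, and the logarithm makes this influence weak.

In Section \ref{sec:blowup} we show that the relative width of the tube decays at a power rate outside a set of dimension zero. In Section \ref{sec:spheres} we construct a stratification of $\Nc$ that gives a meaning to $f$ for arbitrary bubble trees. Section \ref{sec:PDE} contains a rigorous substitute for the equation for $\lambda$. Section \ref{sec:flat} proves vanishing to infinite order at accumulation points, and Section \ref{sec:UCP} shows that this forces regularity.

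\begin{oss}
We do not prove the countability predicted in \cite{Wa}. Nor do we treat bundles with varying fibres, or triholomorphic maps that depend on four or more variables. The proof uses that the tube has a one-dimensional base.
\end{oss}

\section{Dirichlet energy and closed forms}\label{sec:energy}

The theorem is local, so all points of $\Mc$ will lie in a fixed small closed ball. We write $\les$ for inequalities up to a constant. We often use Hardy's inequality $\int_\C|w|^2\les\int_\C|z|^2|\nabla w|^2$ for compactly supported $w$. We also use that $W^{1,2}$ maps $S^2\to\Nc$ have integral homology classes, by the density of smooth maps. An energy bound allows only finitely many real classes, and small energy allows only the zero class.

\textbf{Adapted coordinates.} Fix $x\in\Mc$ and $\xi\in S^2$. Rotating the frame and $(I,J,K)$ by the same element of $SO(3)$, we may assume $e_1=e_\xi$. We use the analytic coordinates
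$$(t,z)\mapsto\exp(z_1e_2-z_2e_3)\exp(te_1)\,x,\qquad z=z_1+iz_2,$$
and call $\{z=0\}$ the \textit{axis}. To work \textit{at scale $r$} means to dilate the coordinates by $1/r$ and to divide energies by $r$. With $\db u:=\p_1u+I\p_2u$, equation \eqref{eq:F} at scale $r$ reads
\begin{equation}\label{eq:adapted}
\p_tu-K\db u=r\big(a(t,z,u)\nabla u+a_0(t,z,u)\big),\qquad a(t,0,\cdot)=0,
\end{equation}
with uniformly smooth coefficients.

\textbf{The stress tensor.} Put $Q_{ab}=\langle\p_au,\p_bu\rangle$ and $T=\frac12(\tr Q)\mathrm{Id}-Q$. If $Iu_1+Ju_2+Ku_3=0$, then
$$\tfrac12(|u_2|^2+|u_3|^2-|u_1|^2)=-\om_I(u_2,u_3),\qquad -\langle u_1,u_2\rangle=-\om_I(u_3,u_1),$$
and similarly for the other components. Thus, up to signs and an error $O(r)(|z||\nabla u|^2+|\nabla u|+1)$, the three rows of $T$ are the vector fields dual to $u^*\om_I$, $u^*\om_J$, $u^*\om_K$. In particular $T_{tt}$ corresponds to $\om_I(\p_1u,\p_2u)$. From now on $Q$ and $T$ denote the limits, as measures and along a subsequence, of these tensors for $u_\ell$. Testing \eqref{eq:closed} with radial fields gives the first of the following standard facts.

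\textbf{Fact 1}: for small $r$, the quantity $\mu(B_r(x))/r+Cr$ is non-decreasing. In particular $\mu(B_r(x))\le\Lambda r$ for a constant $\Lambda$.

\textbf{Fact 2}: there is $\eps_0>0$ with the following property. If $r$ is small and $\mu(B_r(x))\le\eps_0r$, then $u_\ell\to u$ smoothly on $B_{r/2}(x)$, and there $r^m|\nabla^mu|\les_m(\mu(B_r(x))/r)^{1/2}+r$ for $m\ge1$.

See \cite[Sections 2, 3, 7]{BT}, where only the three forms in \eqref{eq:closed} are used, and \cite[Sections 2, 3]{Wa}. By \eqref{eq:closed} and Fact 1, at scale $r$ and for vector fields $X$ supported in a fixed ball,
\begin{equation}\label{eq:div}
\int\p_bX_a\,dT_{ab}=O(r)\|X\|_{C^1}.
\end{equation}
The distance of the energy from the axis is measured by
$$E(x,\xi,r)^2=r^{-3}\int_{B_r}|z|^2\,d\mu+r^{1/2}.$$

\begin{lem}\label{lem:line}
Let $x\in\Sigma$ and $r_j\to0$. Suppose that $\Theta(x_j)\ge\Theta(x)$ and that $\dist(x_j,x)/r_j$ stays in a compact subset of $(0,\infty)$. Then $E(x,\xi,r_j)\to0$ along a subsequence, for some $\xi$.
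\end{lem}

\begin{proof}
Pass to a limit at the scales $r_j$, with $x_j\to x_\infty\neq0$. The limit $T$ is divergence free. The density ratios about $0$ equal $\Theta(x)$. Those about $x_\infty$ are non-decreasing, at least $\Theta(x)$, and tend to $\Theta(x)$ at infinity, so they are constant as well. By the monotonicity identity, at $\mu$-a.e. point $y$ the matrix $dQ/d\mu$ annihilates $y$ and $y-x_\infty$. It therefore has rank at most one off the line $\R x_\infty$. But the equation gives $Q(e,e)\le2(\tr Q-Q(e,e))$ for every unit vector $e$, which excludes rank one. So the limit measure is carried by the line.
\end{proof}

Let $\chi(z)$ be a cut-off equal to $1$ for $|z|\le1/4$ and to $0$ for $|z|\ge1/2$.

\begin{lem}\label{lem:flux}
Let $\theta=\Theta(x)>0$ and suppose $E_j=E(x,\xi,r_j)\to0$. Denote by $\mu_j,Q^j,T^j$ the measures at scale $r_j$. Then for large $j$:
\begin{description}
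\item[(i)] $Q^j_{tt}(B_{3/4})\les E_j^2$, and $\mu_j$ tends to $2\theta$ times length on the axis;
\item[(ii)] the projection of $\chi T^j_{at}$ to $\{|t|<1/2\}$ equals $\theta\delta_{at}\,dt$ up to a measure of mass $O(E_j^2)$.
\end{description}
Moreover $\theta\xi$ lies in the countable set of periods of $(\om_I,\om_J,\om_K)$ on $H_2(\Nc,\mathbb Z)$.
\end{lem}

\begin{proof}
Note that $T_{11}+T_{22}=Q_{tt}$. Take $X=\varphi^2z$ in \eqref{eq:div}, where the cut-off $\varphi$ is independent of $z$ near the axis. The Cauchy--Schwarz inequality gives the bound in (i). In the limit $T=\frac12\mu\,\p_t\otimes\p_t$ is divergence free and carried by the axis. Its density is therefore constant, and equal to $\theta$.

By Fact 2, for large $\ell$ the map $u_\ell$ is $O(E_j)$-close in $C^1$ to a constant $q_j$ near the support of $d\chi$. Let $\om$ be one of the three forms and write $\om=d\lambda$ near $q_j$, with $\lambda(q_j)=0$. The form $\chi u_\ell^*\om+d\chi\wedge u_\ell^*\lambda$ is closed, and its second term is $O(E_j^2)$. Its integral over a slice $\{t=\mathrm{const}\}$ does not depend on $t$. On a slice of bounded energy this integral is the period of $\om$ on the sphere obtained by capping off the slice. So the vector of the three integrals lies in a finite set. By (i) it tends to $(\theta,0,0)$, hence it eventually equals this vector.
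\end{proof}

\section{Blow up analysis}\label{sec:blowup}

We call $x\in\Sigma$ \textit{tame} if there are $\xi$ and $\alpha>0$ such that $E(x,\xi,r)\le r^\alpha$ for all $r\le\alpha$. By Lemma \ref{lem:flux} only countably many $\xi$ occur.

\begin{Prop}\label{prop:tame}
The points of $\Sigma$ that are not tame form a set of Hausdorff dimension zero.
\end{Prop}

Fix a chart of $\Mc$ that distorts lengths by a factor less than $2$, and let $\Sigma_\theta=\{\Theta=\theta\}$. Given $\lambda\in(0,1/100)$, we say that $x\in\Sigma_\theta$ is \textit{flanked at scale $r$} if, in this chart, there are $x',x''\in\Sigma_\theta$ whose distances from $x$ lie in $[4\lambda r,r/10]$ and which satisfy $\langle x'-x,x''-x\rangle<0$.

\begin{lem}\label{lem:decay}
There is a constant $C_1$ such that for all $x\in\Sigma$, $\xi$ and $\lambda$ there is $\eps>0$ with the following property. If $E(r):=E(x,\xi,r)<\eps$, then $E(\lambda r)\le C_1E(r)$. If in addition $x$ is flanked at scale $r$, then $E(\lambda r)\le C_1\lambda^{1/4}E(r)$.
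\end{lem}

\begin{proof}
It suffices to prove the inequalities along a subsequence of any sequence as in Lemma \ref{lem:flux}. Note that $r_j\le E_j^4$.

By Fact 2 and Hardy's inequality, for suitable constants $q_j$ the rescaled maps $(u-q_j)/E_j$ converge smoothly off the axis to an $L^2_{\rm loc}$ solution $w$ of the linear equation $\p_tw=K\db w$. A line is removable for such a solution, because cut-offs around it have gradients bounded in $L^2$ and shrinking supports. So $w$ is smooth, with uniform interior bounds. The limits of the measures
$$\tfrac12E_j^{-2}|z|^2\mu_j,\qquad E_j^{-2}Q^j(z,\p_t),\qquad E_j^{-2}Q^j_{tt}$$
are the corresponding densities of $w$, plus measures $G$, $b$, $k$ on the axis.

\textbf{Convexity.} Use $X=\varphi(t)\chi|z|^2\p_t$ and $X=\varphi(t)\chi z$ in \eqref{eq:div}, divide by $E_j^2$, and subtract the same identities for $w$. This gives $G'=-2b$ and $b'=-k$, so $G$ is a convex function. By \eqref{eq:adapted}, the measure $Q^j(z,z)-\frac12|z|^2\mu_j$ has mass $O(\sigma E_j^2+r_j)$ on $\{|z|<\sigma\}$. The Cauchy--Schwarz inequality therefore gives $b^2\le Gk$, that is $G'^2\le2GG''$. Hence $\sqrt G$ is convex.

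\textbf{Zeros.} Let $(t_j,z_j)$ be points of $\Sigma_\theta$ within distance $1/5$ of the origin at scale $r_j$. Then $z_j\to0$, and we may assume $t_j\to t'$. We claim that $G(t')=0$. The argument is modelled on Simon's non-concentration estimates \cite{Si}. For $s\le1/5$, Fact 1 and Lemma \ref{lem:flux} give, respectively,
\begin{align*}
\int\Big(1-\frac{(t-t_j)^2+|z-z_j|^2}{s^2}\Big)_+d\mu_j&\ge\tfrac83\theta s-O(r_j),\\
\int\Big(1-\frac{(t-t_j)^2}{s^2}\Big)_+\chi\,d\mu_j&=\tfrac83\theta s+O(E_j^2).
\end{align*}
Subtracting,
\begin{equation}\label{eq:nonconc}
\int_{|t-t_j|<s/2}\chi\min(|z-z_j|^2,s^2)\,d\mu_j\les s^2E_j^2 .
\end{equation}
With $s=1/5$ we get $|z_j|\les E_j$, so we may assume $z_j/E_j\to\zeta$. By \eqref{eq:div} with $X=\varphi(t)\chi z_a\p_t$ and Lemma \ref{lem:flux}(ii), the projection of $\chi z\mu_j/2E_j$ to the axis tends to $c\,dt$ for a constant $c\in\C$. By \eqref{eq:nonconc}, $s|c-\theta\zeta|\les s^{3/2}$ for all small $s$, so $c=\theta\zeta$. This applies in particular to the origin. Hence $c=0$, and so $\zeta=0$ always. Now \eqref{eq:nonconc} gives $\int_{|t-t'|<s/2}G\les s^2$, which proves the claim.

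Thus $G(0)=0$, and convexity gives $G(t)\les t^2$ for $|t|\le1/4$. In the flanked case $G$ also vanishes at two points on opposite sides of $[-\lambda,\lambda]$, and hence on this whole interval. The lemma follows from
$$\limsup_j\frac{E(\lambda r_j)^2}{E_j^2}\les\lambda^2+\lambda^{-3}\int_{-\lambda}^\lambda G+\lambda^{1/2}.\qedhere$$
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:tame}}]
The strict local maxima of $\Theta$ are countable. At the other points of $\Sigma$ the density takes countably many values, by Lemmas \ref{lem:line} and \ref{lem:flux}. So it suffices to consider one set $\Sigma_\theta$. Fix $c>0$ and take $\lambda$ so small that $C_1\lambda^{c/8}<1$.

A subset of $\R^3$ that spans no obtuse angle has at most $8$ points \cite{DG}. So, within a ball of radius $\lambda^j$, the points not flanked at scale $\lambda^j$ are covered by $C$ balls of radius $\lambda^{j+1}$, with $C$ absolute. The whole ball is covered by $C\lambda^{-3}$ such balls. Therefore the points flanked at no more than $cj$ of the scales $\lambda,\dots,\lambda^j$ are covered by $O((2C)^j\lambda^{-3cj})$ balls of radius $\lambda^j$. The points for which this happens for infinitely many $j$ form a set of dimension at most $3c+\log(2C)/\log(1/\lambda)$. This bound is as small as we like.

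Any other point $x$ is tame. Indeed, let $s_j$ be the number of $i<j$ such that $x$ is flanked at scale $\lambda^i$, minus $cj/2$. Then $s_j\to\infty$, so there are infinitely many $j_0$ with $s_j\ge s_{j_0}$ for all $j\ge j_0$ (this is Pliss's selection argument). The point $x$ is flanked at each such scale $\lambda^{j_0}$. By Lemma \ref{lem:line} we can choose $\xi$, and then such a $j_0$, with $E(\lambda^{j_0})<\eps$. Induction with Lemma \ref{lem:decay} gives $E(\lambda^j)\le(C_1\lambda^{c/8})^{j-j_0}E(\lambda^{j_0})$ for all $j\ge j_0$.
\end{proof}

\section{Almost holomorphic spheres}\label{sec:spheres}

In this section $\Nc$ carries the complex structure $I$, the K\"ahler form $\om=\om_I$ and the holomorphic symplectic form $\Om=\om_J+i\om_K$. Fix a holomorphic Darboux chart. It identifies an open subset of $\Nc$ with one of $\C^{2n}$, and $\Om$ with the constant form $\Om_0$. Let $\psi$ be a cut-off supported in the chart, and let $U_0$ be a closed ball in the interior of $\{\psi=1\}$. For $\phi:\C\to\Nc$ of finite energy and constant near infinity, and for $e\in\C^{2n}$, define
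$$A(\phi)=\int_\C z\,\phi^*\Om,\qquad B(\phi,e)=\int_\C\Om\big(\psi(\phi)e,\db\phi\big).$$
Fix $\Lambda'>0$. We consider maps such that, for some $q\in U_0$, $\sigma\le1$ and $\delta>0$,
\begin{equation}\label{eq:class}
\phi=q\ \text{ on }\{|z|\ge\sigma\},\qquad \int|\nabla\phi|^2\le\Lambda',\qquad \big\||z|\nabla\phi\big\|_{L^2}+\|\db\phi\|_{L^2}\le\delta .
\end{equation}

\begin{Prop}\label{prop:spheres}
The ball $U_0$ is a finite union of real-analytic submanifolds $S$ with the following property. For each compact $S_0\subset S$ there are $C,\delta_0,\gamma>0$ such that, if \eqref{eq:class} holds with $q\in S_0$ and $\delta<\delta_0$, then
$$|B(\phi,e)|\le C|e|\,\delta^2\log(1/\delta)\quad\text{for } e\in T_qS,\qquad |A(\phi)|\le C(\sigma+\delta^\gamma)\,\delta^2 .$$
\end{Prop}

The trivial bounds are $|B|\les|e|\delta$ and $|A|\les\delta^2$. The improvement reflects the absence of holomorphic $1$-forms on $\CP^1$.

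\subsection{Finite-dimensional models}

A \textit{model} consists of a closed Euclidean ball $Y$, a complex Hilbert space $H$, and real-analytic maps $p,d:Y\to\C^{2n}$, $m:Y\to H$, $l:Y\to H^*$, such that along every path in $Y$
\begin{equation}\label{eq:model}
\big|2\pi i\,\Om_0(\dot p,d)+l(\dot m)\big|\les|m|\,|\dot y| .
\end{equation}
Put $\Delta(y,q)=|m|+|p-q|$ and $\Ac(y,q)=2\pi i\,\Om_0(p-q,d)+l(m)$. Along every path $(y,q)$ we then have
\begin{equation}\label{eq:dA}
\big|\dot\Ac+2\pi i\,\Om_0(\dot q,d)\big|\les\Delta\,|\dot y| .
\end{equation}

The next lemma is a variant of the generic validity of Verdier's condition \cite{Ve}. We use the basic properties of globally subanalytic sets \cite{DM}. We also use Paw\l ucki's theorem \cite{Paw} in the following form: if $y(q,s)$ is bounded and subanalytic on $U\times(0,1)$, with $U$ open, then for some integer $a\ge1$ and some non-empty open $U'\subset U$ the map $y(q,s^a)$ extends analytically across $U'\times\{0\}$.

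\begin{lem}\label{lem:strat}
Given finitely many models, $U_0$ is a finite union of analytic submanifolds $S$ such that, locally uniformly in $q\in S$ and for some $\gamma>0$,
$$|\Om_0(e,d)|\les|e|\,\Delta\quad\text{for }e\in T_qS,\qquad|\Ac|\les\Delta^{1+2\gamma}.$$
\end{lem}

\begin{proof}
Let $S$ be any subanalytic analytic submanifold. We show that the first inequality holds locally off a nowhere dense closed subanalytic subset of $S$. Induction on the dimension then gives the decomposition.

Let $e$ be a local coordinate field on $S$. The function $\sup_y|\Om_0(e,d)|/\Delta$ is subanalytic in $q$, with values in $[0,\infty]$ (we read $0/0$ as $0$). It is therefore enough to show that it is not infinite on an open set. If it were, definable choice and Paw\l ucki's theorem would give a family $y(q,s)$, analytic up to $s=0$, with $s^a|\Om_0(e,d)|>\Delta$ for $s>0$. On this family the analytic map $(m,p-q)$ either vanishes identically or, after restricting $q$, is a power of $s$ times a nowhere vanishing analytic map. In both cases its derivative along $e$ is $O(\Delta)$. So $\p_em=O(\Delta)$ and $\p_ep=e+O(\Delta)$. Now \eqref{eq:model} gives $\Om_0(e,d)=O(\Delta)$, a contradiction.

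Next let $(y(s),q(s))$ be an analytic arc in $Y\times S$ with $\Delta=0$ at $s=0$. Then $\Ac=0$ at $s=0$. By \eqref{eq:dA} and the first inequality, $\dot\Ac=O(\Delta)$, and so $\Ac=O(s\Delta)$. By curve selection, $\Ac=o(\Delta)$ as $\Delta\to0$, locally uniformly in $q$. \L ojasiewicz's inequality turns this into a power gain.
\end{proof}

\subsection{Reduction to the models}

Write $L=\log(1/\delta)$. Proposition \ref{prop:spheres} follows at once from Lemma \ref{lem:strat} and the following statement.

\begin{lem}\label{lem:capture}
There are finitely many models and $C,\delta_0>0$ with the following property. Whenever \eqref{eq:class} holds with $\delta<\delta_0$, some point $y$ of one of the models satisfies, for all $e\in\C^{2n}$,
\begin{equation}\label{eq:capture}
\begin{gathered}
\Delta\le C\delta L,\qquad |B(\phi,e)|\le C\delta\big(|\Om_0(e,d)|+|e|\delta L\big),\\
|A(\phi)-\delta\Ac|\le C(\sigma\delta^2+\delta^3L^2).
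\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
We construct countably many models, and show that every sequence of maps with $\delta\to0$ has a subsequence satisfying \eqref{eq:capture} for one model and one integer $C$. This suffices. Otherwise we could enumerate the pairs (model, $C$) and choose a $j$-th map, with $\delta<1/j$, for which the first $j$ pairs fail. The models are spaces of \v Cech data, in the spirit of \cite{Do,RRS}.

\textbf{Step 1: \v Cech data.} Fix a finite Darboux atlas containing the given chart. Take a finite rooted tree, with a sphere $\C\cup\{\infty\}$ and a coordinate $z_v$ at each vertex $v$. Write $\zeta$ for the coordinate at the root. To the edge from $v$ to its parent $v^-$ attach complex parameters $c_v,\tau_v$, with $\tau_v$ small, and the relation $z_{v^-}=c_v+\tau_vz_v$. The \textit{special points} are the points $z_{v^-}=c_v$, assumed distinct, and the points $z_v=\infty$.

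Cover each sphere by finitely many rational discs, so that each special point lies in one disc of its own and outside the closures of the others. A \textit{piece} $U_a$ is either the pair of discs at the two ends of an edge, or one of the remaining discs. The piece containing $\zeta=\infty$ is $U_\infty$. Fix smaller pieces $U_a'\Subset U_a$ that still cover, a partition of unity $\rho_a$ subordinate to them, and a chart for each piece; on $U_\infty$ we use the given chart. There are countably many such configurations. When all $\tau_v\ne0$, the pieces form a cover of the $\zeta$-sphere, in which each edge gives an annulus.

A \textit{datum} $P$ consists of the parameters $c_v,\tau_v$ and of a holomorphic $L^2$ map into $\C^{2n}$ on each disc. For an edge these are maps $g(z_{v^-})$ and $h(1/z_v)$, with $h(0)=0$, and we put $f_a=g+h$. Thus $f_a=g(z)+h(\tau_v/(z-c_v))$ at one end of the edge and $f_a=g(c_v+\tau_vz)+h(1/z)$ at the other. For the remaining pieces $f_a$ is the given map. With $T_{ab}$ the changes of chart, define the \textit{mismatch} $m=(m_{ab})$ and the vectors $p,d$ by
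$$m_{ab}=f_a-T_{ab}(f_b)\in L^2(U_a\cap U_b'),\qquad f_\infty=p+d/\zeta+O(\zeta^{-2}),$$
and put
$$l(m')=\sum_{a,b}\int\zeta\,\rho_b\,d\rho_a\wedge\Om_0(m'_{ab},df_a).$$
All of these are analytic on an open subset of a separable Hilbert space of data.

The norm of a holomorphic map on a disc is controlled by its norm on a collar of the boundary, and such a collar is covered by the $U_b'$ with $b\neq a$. All other terms in the derivative of $m$ are compact operators. Hence this derivative has closed range and finite-dimensional kernel. Near a zero of $m$, let $Y$ be the set where the orthogonal projection of $m$ to that range vanishes. By the implicit function theorem $Y$ is a finite-dimensional analytic manifold, and every nearby datum $P$ is within $C|m(P)|$ of $Y$. Countably many such neighbourhoods cover the zeros of $m$.

\textbf{Step 2: the residue identity.} We prove \eqref{eq:model} for all paths of data near a zero of $m$. In particular each $Y$ gives a model. By continuity we may assume that all $\tau_v\ne0$.

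The $1$-form $\beta_a=\Om_0(\dot f_a,df_a)$ is holomorphic on $U_a$. It does not depend on which coordinate is held fixed in computing $\dot f_a$, since a change of this coordinate adds to $\dot f_a$ a multiple of $f_a'$. Since $T_{ab}$ is symplectic,
$$\beta_a-\beta_b=\Om_0(\dot m_{ab},df_a)+O(|m||\dot P|)$$
on the support of $\rho_b\,d\rho_a$. By Stokes' theorem and $\sum d\rho_a=0$,
\begin{align*}
-2\pi i\,\Om_0(\dot p,d)&=\lim_{R\to\infty}\oint_{|\zeta|=R}\zeta\beta_\infty=\sum_a\int\zeta\,d\rho_a\wedge\beta_a\\
&=\sum_{a,b}\int\zeta\rho_b\,d\rho_a\wedge(\beta_a-\beta_b)=l(\dot m)+O(|m||\dot P|).
\end{align*}
Consequently \eqref{eq:dA} also holds in the space of data. Passing from $P$ to a nearest point of $Y$ changes $m,p,d$ by $O(\Delta)$ and $\Ac$ by $O(\Delta^2)$. So it is enough to find data that satisfy \eqref{eq:capture} and converge to a zero of $m$.

\textbf{Step 3: the bubble tree.} Fix a small $\varrho>0$ such that every ball $B_{10\varrho}(y)\subset\Nc$ lies in a slightly shrunken chart of the atlas, and lies in $\{\psi=1\}$ if $y\in U_0$. Extend the shrunken charts to smooth maps $\kappa:\Nc\to\C^{2n}$. Suppose that $\phi$ has small energy on a disc or annulus $U$, and that $\phi(\p U)\subset B_\varrho(y)$. Then
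\begin{equation}\label{eq:excursion}
\int_{U\cap\{\phi\notin B_{2\varrho}(y)\}}|\nabla\phi|^2\les\int_U|\db\phi|^2,\qquad\text{and hence}\qquad\int_U|\db(\kappa\circ\phi)|^2\les\int_U|\db\phi|^2 .
\end{equation}
To see this, compose a local K\"ahler potential asymptotic to a multiple of $\dist(\cdot,y)^2$ with a convex function. This gives a closed semipositive $(1,1)$-form $\om'$ that vanishes on $B_{3\varrho/2}(y)$ and equals $\om$ outside $B_{2\varrho}(y)$. Collapsing $B_\varrho(y)$ to a point turns $\phi|_U$ into a sphere of small energy, so $\int_U\phi^*\om'=0$. Since $2\phi^*\om'=|\nabla\phi|_{\om'}^2-|\db\phi|_{\om'}^2$, we obtain \eqref{eq:excursion}.

Now take a sequence satisfying \eqref{eq:class} with $\delta\to0$, and use the coordinate $\zeta=z/\delta$. This divides $A$ and $B$ by $\delta$. In this coordinate $\int|\zeta|^2|\nabla\phi|^2\le1$, so no energy escapes to infinity. By \eqref{eq:excursion}, wherever the energy is small a subsequence converges strongly in $W^{1,2}_{\rm loc}$ to a holomorphic map. Non-constant holomorphic spheres have energy bounded below. These two facts are all that the usual extraction of bubbles \cite{DT,Pa} requires. It gives a tree and parameters such that $\tau_v\to0$, the $c_v$ converge, and:
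\begin{itemize}
\item in each coordinate $z_v$ the maps converge strongly, away from the special points, to a holomorphic sphere;
\item if the discs at the special points are small, then the energy on each dyadic annulus in an edge piece, or in $U_\infty$, is as small as we like.
\end{itemize}

\textbf{Step 4: local holomorphic approximations.} Choose the other discs so small that \eqref{eq:excursion} applies on slightly larger discs, with centres $y_a$ and charts $\kappa_a$. Put $\phi_a=\kappa_a\circ\phi$.

Regard a slightly enlarged edge piece as a cylinder. In each unit segment choose a circle whose image is short. The images of consecutive circles are close. Let $y_a$ be a point on the first image. Suppose the first $j$ images lie in $B_\varrho(y_a)$. Then \eqref{eq:excursion} gives $\|\db\phi_a\|_{L^2}\les\delta$ between the first and the $j$-th circle, so the means of $\phi_a$ on these circles differ by $O(\delta\sqrt j)$. By induction, all the images lie in $B_{\varrho/2}(y_a)$ up to length $10L$. The same argument applies to $U_\infty$, with $y_\infty=q$, starting from $|\zeta|=1/\delta$ and moving inwards.

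Along a subsequence, each edge either always or never has length at most $10L$. Starting from the root, we remove each long edge together with the subtree below it, as follows. On the initial cylinder of length $10L$, the map $\phi_a$ is a holomorphic map of bounded energy plus a map of energy $O(\delta^2)$. The energy of the first decays exponentially towards the middle. So near the middle there is a circle with image in $B_\varrho(y_a)$ on which $\int|\p_\theta\phi|^2\les\delta^2$. Inside this circle we redefine $\phi_a$ as the harmonic extension. The piece becomes an ordinary disc, and still $\|\db\phi_a\|_{L^2}\les\delta$.

The removed map and the harmonic extension form a sphere of bounded energy. Its $\Om$-period is $O(\delta)$, because
\begin{equation}\label{eq:Ombound}
|\phi^*\Om|\les|\nabla\phi|\,|\db\phi| ,
\end{equation}
and so this period eventually vanishes. The removed disc has radius $O(\delta^4)$ in $\zeta$. Therefore the integral of $\zeta(\phi^*\Om-\phi_a^*\Om_0)$ over it is $O(\delta^2)$.

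On each remaining piece we solve a $\db$-equation on $\CP^1$ and write $\phi_a=f_a+\epsilon_a$, with $f_a$ holomorphic and $\|\nabla\epsilon_a\|_{L^2}\les\delta$. Normalize $\epsilon_a$ to have mean zero on one boundary collar. All remaining cylinders have length $O(L)$. Hence $\epsilon_a=O(\delta L)$ in $L^2$ on all overlaps, and $q-p=\epsilon_\infty(\infty)=O(\delta L)$. Along a subsequence the data $(f_a,c_v,\tau_v)$ converge, since the $f_a$ are bounded on slightly larger pieces. By \eqref{eq:excursion} and Poincar\'e's inequality, the part of an overlap where $\phi\notin B_{3\varrho}(y_a)$ has area $O(\delta^2)$. Outside such parts $\phi_a=T_{ab}(\phi_b)$. It follows that $|m|\les\delta L$, so the limit is a zero of $m$ and $\Delta\les\delta L$. It also follows that
\begin{equation}\label{eq:eps}
\epsilon_a=dT_{ab}(f_b)\,\epsilon_b-m_{ab}+O(\delta^2L^2)\qquad\text{in }L^1(U_a\cap U_b').
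\end{equation}

\textbf{Step 5: computation of $B$ and $A$.} We continue to use the coordinate $\zeta$, and take $|e|=1$. The support of $1-\rho_\infty$ is bounded, so it contributes $O(\delta)$ to $B$. The set $U_\infty\cap\{\phi\notin B_{2\varrho}(q)\}$ has bounded area by Hardy's inequality, and it carries energy $O(\delta^2)$. Therefore
$$B=\int\rho_\infty\,\Om_0(e,\db\phi_\infty)+O(\delta)=-\int(\db\rho_\infty)\,\Om_0(e,f_\infty-q)+O(\delta).$$
By the residue theorem the last integral is a fixed multiple of $\Om_0(e,d)$.

For $A$, put $\beta_a'=\Om_0(\epsilon_a,df_a)$. Then $\phi_a^*\Om_0=d\beta_a'+O(|\nabla\epsilon_a|^2)$, and the error vanishes for $|\zeta|\ge\sigma/\delta$, where $\epsilon_a$ is holomorphic. Using \eqref{eq:excursion} and Stokes' theorem,
\begin{align*}
A&=\sum_a\int\rho_a\zeta\,d\beta_a'+O(\sigma\delta+\delta^2)\\
&=2\pi i\,\Om_0(p-q,d)-\sum_{a,b}\int\zeta\rho_b\,d\rho_a\wedge(\beta_a'-\beta_b')+O(\sigma\delta+\delta^2).
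\end{align*}
By \eqref{eq:eps}, $\beta_a'-\beta_b'=-\Om_0(m_{ab},df_a)+O(\delta^2L^2)$ in $L^1$. So $A=\Ac+O(\sigma\delta+\delta^2L^2)$. Returning to the coordinate $z$ gives \eqref{eq:capture}.
\end{proof}

\section{Analysis of the PDE}\label{sec:PDE}

Fix $\xi$ and use adapted coordinates. Fix a submanifold $S$ given by Proposition \ref{prop:spheres} for $\Lambda'=\Lambda+2$. Let $\B$ be a small closed coordinate ball centred on $S$, such that $2\B\subset U_0$ and $S\cap2\B$ is the zero set in $2\B$ of a real-analytic submersion $\pi$. (If $S$ is open, then $\pi=0$.) To form differences of maps, we embed $\Nc$ smoothly in a Euclidean space, in such a way that the embedding is the chart near the support of $\psi$.

\subsection{Smooth solutions and the excess}

A \textit{background} is a smooth solution of \eqref{eq:F} with values in $\B$. For a ball $B_\rho$ centred at the point $t$ of the axis, the \textit{excess} of a smooth map $v$ on this ball is
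$$\Big(\rho^{-3}\int_{B_\rho}\big(|u-v|^2+|z|^2|\nabla(u-v)|^2\big)+\rho^{-3}\int_{B_\rho}|z|^2d\nu\Big)^{1/2}.$$
Let $\eta(t,\rho)$ be the least excess of a background on the ball. The minimum is attained, by interior estimates and Fatou's lemma. If one ball lies in another of comparable radius, then $\eta$ on the first is $\les\eta$ on the second.

Since $\B$ is small, at a small scale $r$ the equation is a small perturbation of an elliptic system with constant coefficients. This gives the following standard facts. All norms are taken at scale $r$.
\begin{description}
\item[(E1)] If $V$ is smooth with values in $2\B$ and $\F V$ is small, then in the interior $\|\nabla V\|_{C^m}\les\osc V+r+\|\F V\|_{C^{m+1}}$. Two solutions with values in $2\B$ satisfy $\|v-v'\|_{C^m}\les\|v-v'\|_{L^2}$ in the interior.
\item[(E2)] If $V$ is $C^2$-close to a constant in $\B$ on a ball, then there is a solution $v$ on this ball with $\|v-V\|_{C^1}\les\|\F V\|_{C^1}$.
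\item[(E3)] Suppose a background $v$ has excess $E$ on a ball, and fix a compact subset of the ball disjoint from the axis. If $E$ is small, then on this subset $\nu=0$, the map $u$ is smooth, and $\|u-v\|_{C^m}\les E$.
\end{description}
Here (E2) follows from the contraction principle, and (E3) from Fact 2 and (E1).

Applying the conjugate Dirac operator to $\F V$ gives an analytic semilinear operator
$$\Pc V=a^{ij}(x)\,\p_i\p_jV+b(x,V,\nabla V).$$
It vanishes wherever $\F V$ vanishes identically, and $\|\Pc V\|_{C^m}\les\|\F V\|_{C^{m+1}}$. At small scales and near constants, its linearization is close to the Laplacian. In the next lemma the chart is regarded as $\R^{4n}$ and is complexified. The proof is a complex form of the parameter trick \cite{An}.

\begin{lem}\label{lem:ext}
Let the domain $P\subset\R^3$ and the path $\Gamma\subset\C^3$ be one of the following:
\begin{description}
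\item[(a)] $P=B_1$ and $\Gamma=\{0\}$;
\item[(b)] $P=\{t^2/\delta^2+|z|^2/4<1\}$, for any fixed $\delta>0$, and $\Gamma=\{(is,0):|s|\le1\}$;
\item[(c)] $P=B_2\setminus\overline B_{1/2}$ and $\Gamma=\{(\pm e^{is},0):|s|\le\pi/2\}$, for either sign.
\end{description}
At small scales, for boundary values $C^{2,1/2}$-close to a constant, the Dirichlet problem for $\Pc v=0$ on $P$ has a unique solution close to that constant. This solution continues analytically along $\Gamma$ to a fixed neighbourhood of $\Gamma$, in $\C^3$ for (a) and in $\C\times\{0\}$ for (b) and (c). The map $\Ec$ from boundary values to continuations is bounded and analytic. In particular $\Ec$ and $d\Ec$ are Lipschitz, and $d\Ec$ is the continuation operator of the linearized equation.
\end{lem}

\begin{proof}
We use maps $\Phi_\sigma:P\to\C^3$ that equal the identity near $\p P$. In (a), $\Phi_\sigma=x+\varphi(x)\sigma$, with $\sigma\in\C^3$ small and $\varphi(0)=1$. In (b), $\Phi_\sigma=(t+\sigma\varphi(t,z),z)$, with $\varphi(0)=1$ and $|\nabla_z\varphi|<1$. In (c), $\Phi_\sigma=e^{\sigma\varphi(y)}x$, with $y=\log|x|$ and $\varphi(0)=1$. Pulling $\Pc$ back by $\Phi_\sigma$ gives operators that are holomorphic in $\sigma$.

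We check that the pulled-back Laplacian is invertible under Dirichlet conditions. This is clear in (a). In (b), for imaginary $\sigma$ and after multiplication by $j=1+\sigma\p_t\varphi$, the operator is in divergence form with symbol
$$j^{-1}(1+\sigma^2|\nabla_z\varphi|^2)\,k_t^2-2\sigma k_t\,k_z\cdot\nabla_z\varphi+j|k_z|^2 .$$
The real part $|j|^{-2}(1-|\sigma|^2|\nabla_z\varphi|^2)k_t^2+|k_z|^2$ is positive definite for $|\sigma|\le1$. In (c), conjugate by $|x|^{1/2}$ and put $j=1+\sigma\varphi'(y)$. The associated form is $\int j^{-1}|\p_yw|^2+j(|\nabla_{S^2}w|^2+|w|^2/4)$, whose real part is coercive for imaginary $\sigma$. Invertibility follows from the Lax--Milgram theorem and Schauder theory.

The implicit function theorem now gives solutions $v_\sigma$, holomorphic in $\sigma$ and in the boundary values. For small real $\sigma$ we have $v_\sigma=v_0\circ\Phi_\sigma$, by uniqueness. Evaluating $v_\sigma$ at the real point of $\Gamma$ gives the continuation.
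\end{proof}

\subsection{Propagation of the excess along the axis}

The next result says that, if the background stays close to $S$ along the axis, then the tube has nearly constant width. The logarithmic factor in the last hypothesis is essential in Section \ref{sec:UCP}.

\begin{Prop}\label{prop:rigid}
There is $C_0$ such that for all $\delta\in(0,1/10]$ and $\eps>0$ there is $\eps'>0$ with the following property. Let $0<E<\eps'$ and $L=\log(1/E)$. Let $v$ be a background on $B_\rho(t_0)$, with values in $\frac12\B$ and excess at most $E$, such that
$$(\rho+\osc v)\,L\le\eps',\qquad\dist(v,S)\le EL^{1/3}\ \text{ on the axis}.$$
Then, whenever $|t_1-t_0|\le\rho/10$,
$$\eta(t_0,\rho/10)\le C_0\,\delta\,\eta(t_1,\delta\rho)+\eps E .$$
\end{Prop}

\begin{proof}
Fix $\delta$ and take a sequence of such situations with $\eps'\to0$. It suffices to prove the inequality along a subsequence, with $o(E)$ in place of $\eps E$. We work at scale $\rho$, with $t_0=0$. Put $\beta=\rho+\osc v+E$, so that $\beta L\to0$.

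\textbf{Step 1: improving the background.} By (E3), $(u-v)/E$ converges smoothly off the axis to an $L^2$ solution $w$ of the linear equation. As in Lemma \ref{lem:decay}, $w$ is smooth. By (E2) there is a solution $v+Ew+o(E)$ on $B_{3/4}$. We rename it $v$. Now $|\nabla v|\les\beta$, $\dist(v,S)\les EL^{1/3}$ on the axis, and $u-v=o(E)$ in $C^1$ on compact sets off the axis. For $\sigma\to0$ sufficiently slowly, we still have $u-v=o(\sigma E)$ in $C^1$, and $\nu=0$, on $\{|z|\ge\sigma/4\}\cap B_{2/3}$.

For each member of the sequence we now replace $u$ by $u_\ell$, with $\ell$ very large. The finitely many excess integrals used below are then the same as for $(u,\nu)$, up to bounded factors and errors $o(E^2)$. We cut off $u-v$ in $\{\sigma/2\le|z|\le\sigma\}$. The resulting map, still called $u$, equals $v$ for $|z|\ge\sigma$. It satisfies \eqref{eq:closed}, and it satisfies \eqref{eq:adapted} up to $o(E)$ in $L^2$. From now on $|t|\le1/2$.

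\textbf{Step 2: moving the background onto $S$.} Let $q(t)$ be the point of $S$ nearest to $v(t,0)$, and let $f(t)=v(t,0)-q(t)$. Then $|q'|\les\beta$ and $|f|\les EL^{1/3}$. Interpolation with the bounds on higher derivatives gives $|f'|\les E^{0.9}$. Let $\kappa(z)$ be a logarithmic cut-off, equal to $1$ for $|z|\le E^{1/2}$ and to $0$ for $|z|\ge E^{1/4}$, with $\int|\nabla\kappa|^2\les1/L$. We may assume $\sigma>E^{1/4}$. Put $\tilde v=q+\kappa f$ and $b=v-\tilde v$. Then
$$\|\nabla(\kappa f)\|_{L^2}\les EL^{-1/6}+E^{1.15}=o(E),\qquad|b|=o(1)\,|z| .$$
Define $\tilde u=\Psi_b(u)$, where $\Psi_b(y)=y-\psi(y)b$. Then $\tilde u=q(t)$ for $|z|\ge\sigma$. Moreover $\tilde u$ satisfies \eqref{eq:closed}, because the map $(x,y)\mapsto\Psi_{b(x)}(y)$ changes closed forms by exact ones.

Let $P=\nabla u-\psi(u)\nabla v$ and $\tilde P=\nabla\tilde u-\psi(\tilde u)\nabla\tilde v$. We have $|P-\nabla(u-v)|\les\beta|u-v|$, so $\||z|P\|_{L^2}\les E$. Subtracting the equations \eqref{eq:adapted} for $u$ and $v$ gives, up to the cut-off error,
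$$|P_t-K(P_1+IP_2)|\les\beta|u-v|+\rho|z||P| .$$
Also $|\tilde P-d\Psi_bP|\les\beta|u-v|+|\nabla(\kappa f)|$, since the left side vanishes when $u$ is near $v$. Finally, $d\Psi_b$ commutes with $I$ and $K$ up to $O(|b|)$. Altogether
\begin{equation}\label{eq:tilde}
\p_t\tilde u=\psi(\tilde u)\,q'(t)+K\db\tilde u+R,\qquad\|R\|_{L^2}=o(E).
\end{equation}

\textbf{Step 3: two identities.} Let $\phi_t=\tilde u(t,\cdot)$. Let $h(t)$, $D(t)$ and $r(t)$ be the $L^2(\C)$-norms of $|z|\nabla\phi_t$, $\db\phi_t$ and $R(t,\cdot)$. Then $\int h^2dt\les E^2$. The period $\int\phi_t^*\om$ does not depend on $t$, so $\phi_t$ has energy at most $\Lambda+1+D^2$. Put $A(t)=A(\phi_t)$ and $G(t)=\int|z|^2\phi_t^*\om$. By \eqref{eq:Ombound},
\begin{equation}\label{eq:AG}
|A|\les hD,\qquad|h^2-2G|\le\sigma^2D^2 .
\end{equation}
Since $\tilde u^*\Om$ and $\tilde u^*\om$ are closed,
$$A'=i\int\Om(\p_t\tilde u,\db\phi_t),\qquad G'=-2\int\om(\p_t\tilde u,\p_\theta\phi_t).$$
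We insert \eqref{eq:tilde}. In the first identity we use $i\Om(KX,X)=|X|^2$. In the second we write the $1$-form $\om(\psi q',\cdot)$ on $\Nc$ as an exact form, which contributes nothing, plus a form of size $O(\beta|y-q|)$ at $y$. With Hardy's inequality we obtain
\begin{equation}\label{eq:ODE}
A'=D^2+iB(\phi_t,q')+O(rD),\qquad|G'|\les h(D+r)+\beta h^2 .
\end{equation}

\textbf{Step 4: conclusion.} Put $\delta(t)=h+D+E$. If $\delta(t)<\delta_0$, Proposition \ref{prop:spheres} gives $|B|\les\beta L\,\delta(t)^2$. Otherwise $|B|\les\beta D\les\beta\,\delta(t)^2$. In both cases $|B|=o(1)\,\delta(t)^2$. So for a fixed cut-off $\varphi(t)$, \eqref{eq:ODE} gives
\begin{equation}\label{eq:cacc}
\int\varphi^2D^2\les\int|\varphi\varphi'|\,|A|+o(E^2).
\end{equation}
We shrink the $t$-interval slightly at each of the next steps. By \eqref{eq:AG} and \eqref{eq:cacc}, $\int D^2\les E^2$. Then \eqref{eq:ODE} gives $|G|\les E^2$, and so $h\les E+\sigma D$ pointwise. Where $\delta(t)\le\sqrt E$, Proposition \ref{prop:spheres} gives $|A|=o(1)\,\delta(t)^2$. Elsewhere $D\gg E$, so $|A|\les(E+\sigma D)D=o(1)D^2$. Hence $\int|A|=o(E^2)$, and \eqref{eq:cacc} improves to $\int D^2=o(E^2)$. By \eqref{eq:ODE}, $G$ is then constant up to $o(E^2)$ on $\{|t|\le1/4\}$. Using Step 2 and Hardy's inequality,
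$$\eta(0,1/10)^2\les\int_{|t|<1/8}h^2+o(E^2)\les\delta^{-1}\int_{|t-t_1|<\delta/2}h^2+o(E^2).$$
By (E1), the optimal background on $B_\delta(t_1)$ differs from $v$ by $O_\delta(E)$ in $C^1$ on interior subsets. Since $\sigma\to0$, the last integral is therefore $\les\delta^3\eta(t_1,\delta)^2+o(E^2)$, with a constant independent of $\delta$.
\end{proof}

\section{Vanishing to infinite order}\label{sec:flat}

Let $x$ be tame. By the Hardy and Poincar\'e inequalities there is a point $q(x)\in\Nc$ with $r^{-3}\int_{B_r}|u-q(x)|^2\les r^{2\alpha}$. Fix $\xi,S,\B$ as before and $\alpha\in(0,1)$, and put
$$\Tc=\big\{x\in\Sigma:\ E(x,\xi,r)\le r^\alpha\text{ for }r\le\alpha,\ \ q(x)\in S\cap\tfrac14\B\big\}.$$
Countably many sets of this form cover the tame points.

For $x\in\Tc$, use coordinates centred at $x$. Write $\eta(r)=\eta(0,r)$, and let $v_r$ be an optimal background on $B_r$. By Lemma \ref{lem:ext}(a) there is $c_0>0$ such that $v_r$ is holomorphic on the complex ball of radius $2c_0r$. Put
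$$f_r(\tau)=\pi(v_r(\tau,0)),\qquad\n(r)=\eta(r)+\sup_{|\tau|\le c_0r}|f_r| .$$
By (E2) we have $\n(r)\les r^\alpha$, and $v_r=q(x)+O(r^\alpha)$ on $B_{r/2}$. By (E1) and Lemma \ref{lem:ext}(a), for $r/2\le s\le r$,
\begin{equation}\label{eq:step}
\eta(s)+\sup_{|\tau|\le c_0s}|f_s-f_r|\les\eta(r).
\end{equation}
We call $x$ \textit{flat} if $\n(r)=O(r^m)$ for every $m$. Let $c_1=c_0/10$.

\begin{lem}\label{lem:taylor}
Let $0<b<m$, with $b$ not an integer, and let $\eps>0$. There is $r_0>0$ such that, for every $x\in\Tc$ at which $\n(s)=O(s^b)$ and every $r\le r_0$,
$$\eta(c_1r)+\sum_{i<b}r^i|f_{c_1r}^{(i)}(0)|\le\eps\,(\n(r)+r^m).$$
\end{lem}

\begin{proof}
Let $\n^*=\sup_{s\le r}(r/s)^b(\n(s)+s^m)$, which is finite. For $s\le r$, apply Proposition \ref{prop:rigid} to $v_s$ on $B_{c_0s}$, with $E=C(\n(s)+s^m)$. The hypotheses hold for small $r_0$, uniformly in $x$, because $s^\alpha\log(1/s)\to0$. Choose $\delta$ and $\eps$ small in that proposition. Then, for any prescribed $\eps_1>0$,
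$$\eta(s)\le\eps_1(s/r)^b\,\n^*\qquad\text{for }s\le c_1r .$$
For $i<b$ we have $f_s^{(i)}(0)\to0$ as $s\to0$. Summing \eqref{eq:step} over dyadic scales therefore gives
$$\sum_{i<b}s^i|f_s^{(i)}(0)|\les\eps_1(s/r)^b\,\n^*\qquad\text{for }s\le c_1r.$$
By Taylor's formula and \eqref{eq:step}, for small $\lambda$ and $s\le c_1r$,
$$\n(\lambda s)\le C\lambda^{\lceil b\rceil}\n(s)+C_\lambda\,\eps_1(s/r)^b\,\n^* .$$
Choose first $\lambda$ and then $\eps_1$ small. The scales below $\lambda c_1r$ then contribute at most $\n^*/2$ to the supremum defining $\n^*$. Hence $\n^*\les_\lambda\n(r)+r^m$, and the lemma follows on decreasing $\eps_1$.
\end{proof}

\begin{Prop}\label{prop:flat}
Every non-isolated point of $\Tc$ is flat.
\end{Prop}

\begin{proof}
Suppose $x\in\Tc$ is not flat. Let $d\ge1$ be the least integer such that $\n(r)$ is not $O(r^{d+1/2})$. For a small fixed $r_1$ put
$$\NN(r)=\sup_{r\le s\le r_1}(r/s)^{d+1/2}\,\n(s).$$
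Then $\NN(r)/r^{d+1/2}\to\infty$, and $\NN$ takes comparable values at comparable scales. Lemma \ref{lem:taylor} applies with $b=d-1/2$ if $d\ge2$, and with $b=\alpha$ if $d=1$. It shows that $\eta(r)$ and the Taylor terms of $f_r$ of degree less than $d$ are $o(\NN(r))$. By \eqref{eq:step}, the Taylor remainder after degree $d$ is bounded by a multiple of $r^{d+1}+\sum\eta(s)(r/s)^{d+1}$, where the sum is over dyadic $s\ge r$. This is also $o(\NN(r))$. So there are vectors $a(r)$ such that
\begin{equation}\label{eq:mono}
\eta(r)=o(\NN(r)),\qquad f_r(\tau)=a(r)\tau^d+o(\NN(r))\quad\text{for }|\tau|\le c_0r,
\end{equation}
and $a(s)-a(r)=o(\NN(r)/r^d)$ for $r/2\le s\le r$.

We claim that $|a(r)|r^d\gtrsim\NN(r)$ for all small $r$. There are arbitrarily small $r$ with $\n(r)\ge\frac34\NN(r)$, and for these $\NN(r)\le2|a(r)|(c_0r)^d$. If this last inequality holds at a small $r$, then \eqref{eq:mono} gives $\NN(r/2)\le(\sqrt2+o(1))|a(r/2)|(c_0r/2)^d$. So it persists at all smaller dyadic scales, which proves the claim.

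Now suppose that points $x'=(t',z')$ of $\Tc\setminus\{x\}$ tend to $x$. Define $r$ by $|x'|=c_1r$, and use primes for the quantities centred at $x'$. The two axes are integral curves of the same analytic field, so they stay at distance comparable to $|z'|$; the upper bound also holds for complex time. Testing with $v_r$ gives $\n'(r/2)\les\n(r)+|z'|/r$. By Lemma \ref{lem:taylor} at $x'$, with $b=\alpha$ and $s=c_1r/2$,
\begin{equation}\label{eq:xprime}
\eta'(s)+|f'_s(0)|=o\big(\NN(r)+|z'|/r\big).
\end{equation}
Since $x'\in\Sigma$ and $v_r$ has energy $o(r)$ on $B_{r/2}$, the measure $|\nabla(u-v_r)|^2+\nu$ has mass $\gtrsim r$ on $B_{s/2}(x')$. Every point of this ball is at distance $\gtrsim|z'|$ from one of the two axes. On it $v_r-v_s'=O(\eta(r)+\eta'(s))$ in $C^1$, at scale $r$. Hence $|z'|/r\les\eta(r)+\eta'(s)$. By \eqref{eq:mono} and \eqref{eq:xprime} it follows that $|z'|/r=o(\NN(r))$. Then $|t'|\gtrsim r$, and
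$$|f_r(t')|\les|f_s'(0)|+\eta(r)+\eta'(s)+|z'|/r=o(\NN(r)).$$
This contradicts \eqref{eq:mono} and the claim.
\end{proof}

\section{Unique continuation -- proof of Theorem \ref{thm:main}}\label{sec:UCP}

\begin{Prop}\label{prop:UCP}
Every flat point is regular.
\end{Prop}

Let $x$ be flat and $q=q(x)$. We work at a very small scale $R_0$. We shall prove that the excess is bounded, up to a subexponential factor, by $\sin^k(|t|/R)$, with $k\to\infty$ and $R$ bounded below.

\subsection{The induction}

\textbf{Patching.} Let $\rho(t)\le|t|/100$ be positive for $t\neq0$, with Lipschitz constant at most $1/100$. Suppose that $e(t):=\eta(t,\rho(t))$ is small. Choose points $t_i$ on the axis, spaced about $\rho_i/10$ apart, where $\rho_i=\rho(t_i)$. Let $v_i$ be an optimal background on $B_i=B_{\rho_i}(t_i)$. Choose cut-offs $\chi_i\ge0$ supported in $\frac12B_i$, with the natural derivative bounds, such that $\sum\chi_i\le1$ with equality on $\{|z|\le\rho(t)/10\}$. Put
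$$V=u+\sum_i\chi_i(v_i-u),\qquad e_i=\sup\{e(t):|t-t_i|\le3\rho_i\}.$$
By (E1) and (E3), the excess of $V$ on $B_i$ and the $C^m$-norms of $\F V$ on $B_i$, at scale $\rho_i$, are $\les e_i$. Outside the balls $B_i$ we have $V=u$.

Suppose that $\rho(t)\gtrsim|t|$. By flatness and (E3), $V-v_{2r}$ is then $O(r^m)$ in every $C^j$-norm on $B_r\setminus B_{r/2}$, for every $m$. The same holds for $v_r-v_{2r}$ on $B_{r/2}$. Hence $V$ is smooth at the origin, and $e(t)$ and $\pi(V(t,0))$ vanish to infinite order there.

Let $Z_r=\{|t|<r,\ |z|<10\}$ and define
$$X_V(r)=\|\F V\|_{C^5(Z_r)}+\Big(\int_{Z_r}\big(|u-V|^2+|z|^2|\nabla(u-V)|^2\big)+\int_{Z_r}|z|^2d\nu\Big)^{1/2}.$$
For a small $\eps_1>0$, consider the following statement.
\begin{description}
\item[$H(k,R)$:] There is a smooth map $V$ on $Z_{r_k}$, where $r_k=R(\frac\pi2-k^{-1/20})$, such that $V=u$ and $\nu=0$ on $\{|z|>|t|\}$, and
$$|V-q|\le\eps_1(1-1/k),\qquad X_V(r)\le\exp(k^{0.85})\sin^k(r/R)\quad\text{for }r\le r_k .$$
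\end{description}

\begin{lem}\label{lem:induct}
If $\eps_1$ is small, $R_0\le\eps_1$, $k\ge k_0(\eps_1)$ and $\frac12\le R\le1$, then $H(k,R)$ implies $H(k',R')$ with $k'=\lfloor1.05k\rfloor$ and $R'=R(1-k^{-1/100})$.
\end{lem}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:UCP}}]
Fix $\eps_1$, and then a large $k_0$. By flatness, patching with $\rho=|t|/100$ gives $H(k_0,1)$ once $R_0$ is small. Iterate Lemma \ref{lem:induct}. The exponents grow geometrically, so the radii stay above $1/2$ if $k_0$ is large. We obtain maps $V$ with $X_V(1/4)\to0$. By (E1) they converge to a smooth solution near the origin, and this limit is $u$. Also $\nu$ is carried by the axis.

The defect parts of the limits of $u_\ell^*\om_I$, $u_\ell^*\om_J$, $u_\ell^*\om_K$ are now closed and carried by the axis. By Section \ref{sec:energy} they are exactly dual to the rows of the defect part $T^\nu$ of $T$, since the error term vanishes on the axis or is equi-integrable. Testing with $\varphi(t)z$ gives $Q^\nu_{tt}=0$. So the first row of $T^\nu$ is $\frac12\nu\,\p_t$. It is divergence free, and hence $\nu$ has constant density.
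\end{proof}

We turn to Lemma \ref{lem:induct}. Let $V_0$ be the map given by $H(k,R)$. Dilate by a bounded factor so that $R'=1$. For a large constant $M$, to be fixed before $\eps_1$, put
$$p=\lfloor1.1k\rfloor+\tfrac12,\qquad W(t)=|\sin t|,\qquad\rho(t)=M|\tan t|/p ,$$
on the interval of $t\in(-\frac\pi2,\frac\pi2)$ where $\cos t\ge\frac18k^{-1/10}$. From now on implicit constants may depend on $M$, but not on $k$ or $\eps_1$. We have $|t|/k\le\rho(t)\les k^{-0.9}|t|$, and $W^p$ changes by a bounded factor over distances $O(\rho)$.

For $r\le\pi/2$ we have $\sin(r/R)\le\min(W(r),1-ck^{-1/50})$. Hence $X_{V_0}(r)\le\exp(-k^{0.95})W(r)^{0.99k}$. By (E1) and (E2),
\begin{equation}\label{eq:apriori}
e(t)\le\exp(-k^{0.9})\,W(t)^{0.8p}.
\end{equation}
By Fact 2, on $\{|z|\ge\rho(t)/10\}$ we have $\nu=0$ and $u$ is smooth. The patched map $V$ is smooth on $\{\cos t\ge\frac16k^{-1/10}\}$, and it is closer to $V_0$ than any power of $1/k$. So $|V-q|\le\eps_1(1-1/k')$. By (E1), where $\cos t\ge\frac14k^{-1/10}$ and $|z|\le9$,
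\begin{equation}\label{eq:Vsmall}
|\nabla^mV|\les\eps_1(\cos t)^{-m}\qquad(m=1,2,3).
\end{equation}
Let $\Upsilon=\max\{1,\sup e(t)/W(t)^p\}$, which is finite by flatness. The key estimate is the following.

\begin{lem}\label{lem:trace}
If $\cos t>k^{-1/10}$, then $|\pi(V(t,0))|\les\big(\exp(k^{0.8})+\Upsilon\log^2k\big)\,W(t)^p$.
\end{lem}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:induct}}]
It suffices to show that $\Upsilon\le\exp(k^{0.82})$. Indeed $X_V(r)\les(k/r)^C\,\Upsilon W(r)^p$, and this then gives $H(k',1)$.

Suppose not, and choose $t$ with $e(t)\ge\frac12\Upsilon W(t)^p$. Since $e(t)\le1$, we have $\cos t\ge2k^{-1/10}$. At the scale of the ball $B_{10\rho(t)}(t)$, both $\F V$ and the excess of $V$ are $\les e(t)$. By (E2) there is a background $v$ on this ball, within $O(e(t))$ of $V$, whose excess is at most $E:=C_Me(t)$, with $C_M\ge1$. By \eqref{eq:apriori} and the choice of $t$,
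$$\tfrac12k^{0.9}\le L=\log(1/E)\le p\,|\log W(t)| .$$
Lemma \ref{lem:trace} gives $\dist(v,S)\les E\log^2k$ on the axis, and this is less than $EL^{1/3}$ for large $k$. The radius of the ball in $\Mc$ is $O(R_0\rho)$. By \eqref{eq:Vsmall},
$$(R_0\rho+\osc v)\,L\les\eps_1\frac{W|\log W|}{\cos^2t}+EL\les\eps_1 .$$
So Proposition \ref{prop:rigid} applies with $\delta=1/20$ and any prescribed $\eps$, provided that $\eps_1$ is small. Take $t_1$ at distance $\rho(t)$ from $t$, towards the origin. Since $\log\sin$ is concave, $W(t_1)^p\le e^{-M}W(t)^p$. Therefore $\eta(t_1,\rho(t)/2)\le3e(t_1)\le6e^{-M}e(t)$, and
$$e(t)\le\big(C_0e^{-M}+\eps C_M\big)\,e(t).$$
This is absurd if $M$ is chosen large and then $\eps$ small.
\end{proof}

\subsection{Almost holomorphic extension -- proof of Lemma \ref{lem:trace}}

We extend $V(t,0)$ to complex times $\tau=t+is$ in the lens
$$\mathbb L=\big\{|t|<\pi/2,\ |\sin\tau|^2<1-k^{-1/5}\big\},\qquad|\sin\tau|^2=\sin^2t+\sinh^2s ,$$
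in such a way that the $\db$-derivative at $t+is$ is essentially controlled by the excess at the same time $t$. The use of almost holomorphic extensions to prove quasianalyticity goes back to Dyn'kin \cite{Dy}. On $\mathbb L$ we have $\cos t>k^{-1/10}$ and $|s|\le\cos t$.

Write $\Pc V=\sum g_i$, where $g_i$ is supported in $B_i$ and has $C^1$-norm $\les e_i$ at scale $\rho_i$. Put $d(t)=|\sin2t|$, and note that $\rho\ll d\les k\rho$. We use small constants $c_2\gg\delta\gg c_3$, chosen before $\eps_1$. Sizes of maps on real domains are measured in $C^{2,1/2}$, at the scale of the domain. By \eqref{eq:Vsmall}, Lemma \ref{lem:ext} applies on all the domains below.

\textbf{Step 1: extension near the real axis.} For real $t\ne0$ let $B^t=B_{d(t)/100}(t)$. Put $\lambda(t)=k^C\max\{e_i:t_i\in4B^t\}$, with $C$ large. For $t'\in4B^t$, concavity gives
$$\log W(t')\le\log W(t)+0.08\cos^2t\le0.84\log W(t).$$
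Since $1.9\cdot0.8\cdot0.84>1.2$, it follows from \eqref{eq:apriori} that, for small $c_2$,
\begin{equation}\label{eq:quad}
\lambda(t)^{1.9}\le\exp(-k^{0.9})\,W(t')^p\qquad\text{for }|t'-t|\le4c_2d(t).
\end{equation}
Thus quadratic errors are negligible.

Let $v^t$ solve $\Pc v=0$ on $2B^t$ with the boundary values of $V$. Then $V-v^t=O(\lambda(t))$. Let $w_i$ solve the linearization of $\Pc$ at $v^{t_i}$ on $B^{t_i}$, with right-hand side $g_i$ and zero boundary values. The usual bound for the Green matrix gives
$$|w_i(x)|\les\frac{e_i\rho_i}{\rho_i+|x-t_i|},\qquad|\nabla w_i|\les e_i/\rho_i .$$
Apply Lemma \ref{lem:ext}(c) on the annuli centred at $t_i$. It shows that, within the disc $|\tau-t_i|\le d(t_i)/250$, the function $w_i(\cdot,0)$ continues analytically to the two regions $\pm(t-t_i)\ge3\rho_i$, with the bound $Ce_i\rho_i/|\tau-t_i|$. In the strip $|t-t_i|\le4\rho_i$ we use a cut-off in $t$ to pass from these continuations to the function $w_i(t,0)\varphi(s/\rho_i)$, where $\varphi$ is a bump function with $\varphi(0)=1$. The result is an extension $\tilde w_i$ of $w_i(\cdot,0)$ such that
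\begin{equation}\label{eq:dbw}
|\db\tilde w_i|\les\frac{e_i}{\rho_i+|s|}\,\mathbf 1_{\{|t-t_i|\le4\rho_i\}} .
\end{equation}

Fix a real $t_0\neq0$, and let sums run over the indices with $t_i\in\frac15B^{t_0}$. Write $\lambda=\lambda(t_0)$. On $\frac1{10}B^{t_0}$ we have $\Pc(V-\sum w_i)=O(\lambda^2)$, because the linearizations at $V$ and at $v^{t_i}$ differ by $O(\lambda)$. Solving a Dirichlet problem, we find on this ball
\begin{equation}\label{eq:split}
V=\hat v+\sum w_i+O(\lambda^2),\qquad\Pc\hat v=0 .
\end{equation}
Continue $\hat v$ by Lemma \ref{lem:ext}(a), and put $F_{t_0}=\hat v(\cdot,0)+\sum\tilde w_i$. We use this function on the \textit{near disc} $|\tau-t_0|<c_2d(t_0)$.

Suppose that two near discs meet. The difference of the two functions is holomorphic and bounded on a disc $|\tau-t_0|<c\,d(t_0)$, with $c$ independent of $c_2$. Indeed, the terms $\tilde w_i$ that are not holomorphic there cancel. On the real diameter the difference is $O(\lambda^2)$. By the two-constants theorem it is $O(\lambda^{1.9})$ on the near discs, if $c_2$ is small.

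\textbf{Step 2: extension away from the real axis.} Suppose that $\tau\in\mathbb L$, $|s|\ge c_2d(t)/8$ and $|t'-t|\le4\delta|s|$. If $\delta\ll c_2$, then
$$\sin^2t'\le\sin^2t+4\delta|s|\,d(t)+16\delta^2s^2\le|\sin\tau|^2-s^2/2 .$$
Also $s^2\gtrsim k^{-1/5}|\sin\tau|^2$. Therefore
\begin{equation}\label{eq:slack}
\big(\sin^2t'+s^2/4\big)^{p/2}\le\exp(-ck^{0.8})\,|\sin\tau|^p .
\end{equation}

For $\tau_0=t_0+is_0\in\mathbb L\setminus\{0\}$ with $|s_0|\ge c_2d(t_0)/4$, let $P(\tau_0)$ be the domain of Lemma \ref{lem:ext}(b), dilated by $|s_0|$ and centred at $t_0$. Let $v_{\tau_0}$ solve $\Pc v=0$ on $2P(\tau_0)$ with the boundary values of $V$. Let $F_{\tau_0}$ be the continuation of $v_{\tau_0}(\cdot,0)$ along the vertical segment to the \textit{far disc} $|\tau-\tau_0|<c_3|s_0|$.

Only sources with $|t_i-t_0|\le3\delta|s_0|$ meet $2P(\tau_0)$. At scale $|s_0|$ they have size at most
$$C(|s_0|/\rho_i)^3e_i\les k^3\,\Upsilon\,|s_0|^3\,W(t_i)^{p-3}.$$
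By \eqref{eq:slack}, for every $\tau\in\mathbb L$ in the far disc,
\begin{equation}\label{eq:far}
V-v_{\tau_0}=O(\omega(\tau)),\qquad\omega(\tau):=\Upsilon\exp(-k^{0.7})\,|\sin\tau|^p .
\end{equation}
If the far discs of $\tau_0$ and $\tau_1$ meet, then $P(\tau_0)\subset2P(\tau_1)$. Since $\Ec$ is Lipschitz, $F_{\tau_0}-F_{\tau_1}=O(\omega)$ on the overlap.

\textbf{Step 3: matching.} Suppose that the far disc of $\tau_1$ meets the near disc of $t_0$. Then $2P(\tau_1)\subset\frac1{10}B^{t_0}$, so \eqref{eq:split} holds there. The terms $w_i$ with $|t_i-\mathrm{Re}\,\tau_1|\le2\delta|\mathrm{Im}\,\tau_1|$, and their extensions, add up to $O(\omega)$ by \eqref{eq:slack}. The remaining $w_i$ solve homogeneous linearized equations on $P(\tau_1)$. For these, $d\Ec_{v^{t_i}}w_i=\tilde w_i$, by uniqueness of analytic continuation. Summing over the remaining indices, and using \eqref{eq:far} and the Lipschitz continuity of $d\Ec$, we get on the overlap
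$$F_{\tau_1}=\Ec\Big(\hat v+\sum w_i\Big)+O(\omega+\lambda^2)=\Ec(\hat v)+\sum d\Ec_{v^{t_i}}w_i+O(\omega+\lambda^2)=F_{t_0}+O(\omega+\lambda^2).$$

\textbf{Step 4: the Schwarz lemma.} The near and far discs cover $\mathbb L\setminus\{0\}$, and their radii are $\gtrsim k^{-1/10}|\tau|$. Patch the local functions with a Whitney partition of unity, and compose with the holomorphic extension of $\pi$. We obtain a bounded function $F$. By \eqref{eq:split} and \eqref{eq:quad}, $F(t)=\pi(V(t,0))+O(W(t)^p)$ on the real axis. By \eqref{eq:dbw}, \eqref{eq:quad} and the estimates on overlaps,
$$|\db F|\les\frac{\Upsilon\,|\sin\tau|^p}{|\tau|/k+|s|}.$$
Let $\Xi=(\sin\tau)^{p+1/2}$, which is holomorphic because $p+\frac12$ is an integer. Let $\Phi$ be the Cauchy transform over $\mathbb L$ of $\db F/\Xi$. The integral of $(|\tau'|/k+|s'|)^{-1}$ over an annulus $|\tau'|\sim a$ is $O(a\log k)$. Against the kernel $|\tau-\tau'|^{-1}$, and for $a\sim|\tau|$, it is $O(\log^2k)$. Summing over dyadic annuli with the weight $a^{-1/2}$ gives
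$$|\Phi(\tau)|\les\Upsilon\,|\tau|^{-1/2}\log^2k .$$
The function $F-\Xi\Phi$ is bounded and holomorphic on $\mathbb L\setminus\{0\}$, hence on $\mathbb L$. It is $O(|t|^p)$ on the real axis as $t\to0$, because $\pi(V(t,0))$ vanishes to infinite order. So it is divisible by $\Xi$. On $\p\mathbb L$ we have $|\tau|\gtrsim1$ and $|\Xi|\ge\exp(-k^{0.8})$. The maximum principle gives
$$|F/\Xi-\Phi|\les\exp(k^{0.8})+\Upsilon\log^2k\qquad\text{on }\mathbb L .$$
Restricting to the real axis proves Lemma \ref{lem:trace}.\qed

\subsection{Conclusion}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
The regular points are open in the closed set $\Sigma$. By Proposition \ref{prop:tame}, the points that are not tame form a set of dimension zero. The tame points are covered by countably many sets $\Tc$. Each of these has countably many isolated points, and all its other points are regular by Propositions \ref{prop:flat} and \ref{prop:UCP}.
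\end{proof}

\end{document}
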